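\documentclass[a4paper,10pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\hh}{\hat{h}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\ab}{\mathrm{ab}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\trop}{trop}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
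\newtheorem{claim}{Claim}
\newtheorem*{question}{Question}

\title{Lower bounds for heights on abelian varieties with bad reduction
over a field of roots of all orders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K$ be a number field and $L$ the field generated over $K^{\ab}$ by the roots of all orders of finitely many elements of $K$. Let $A$ be an abelian variety over $K$, no geometrically simple factor of which has potentially good reduction everywhere. We prove that the N\'eron--Tate height of a non-torsion point of $A$ is bounded below by a constant times a negative power of its degree over $L$. In particular, $A(L)$ has the Bogomolov property, as predicted by a conjecture of R\'emond and Plessis. We obtain the same bound over the division fields of a semiabelian variety, under a condition on the reduction of its abelian quotient.
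\end{abstract}

\section{Introduction}

Let $K$ be a number field, $A$ an abelian variety over $K$ of dimension $g>0$, and $\hh$ the N\'eron--Tate height attached to a symmetric ample line bundle on $A$. For an algebraic extension $L$ of $K$, one says that $A(L)$ has the \emph{Bogomolov property} if $\hh$ has a positive lower bound on the non-torsion points of $A(L)$. This holds for number fields by Northcott's theorem and fails for $\Qb$. We study it for fields such as
\[
K(\mu_{\infty},2^{1/2},2^{1/3},2^{1/4},\dots),
\]
where $\mu_\infty$ is the group of all roots of unity.

\begin{question}
Let $\Gamma\subset\Qb^{\times}$ be a subgroup of finite rank. Does $A(K(\Gamma))$ have the Bogomolov property?
\end{question}

\noindent
R\'emond \cite[Conjecture 3.4]{Re} proposed a generalization of Lehmer's conjecture which locates the small points of a torus, or of an abelian variety, over the field generated by a subgroup of finite rank. Plessis \cite{Pl1} extended its Bogomolov-type part to semiabelian varieties (see also \cite{CD}). Applied to $\Gm\times A$, this conjecture predicts a positive answer. It makes the same prediction for $\Gamma\subset(\Gm^r\times B)(\Qb)$, where $B$ is an abelian variety sharing no geometric isogeny factor with $A$.

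If $\Gamma=\mu_\infty$, the answer is positive. Indeed, after work of Amoroso and Dvornicich \cite{AD} on the Weil height and of Baker \cite{Ba} on elliptic curves, Baker and Silverman \cite{BS} proved the Bogomolov property for $A(K^{\ab})$. Habegger \cite{Ha} proved it for $E(\Q(E_{\tors}))$, where $E$ is an elliptic curve over $\Q$; his method needs a supersingular prime (cf.\ \cite{Sa}). For groups of positive rank, Amoroso \cite{Am}, Plessis \cite{Pl1,Pl2}, and Conti, Del Corso, Plessis and Terracini \cite{CDPT} obtained cases of the conjecture in which one divides only by powers of finitely many primes. Another approach uses a place $v$ at which $A$ degenerates. It gives the Bogomolov property over extensions with \emph{bounded ramification} at $v$: see \cite{Ba,BP,Po} for elliptic curves, Gubler \cite{Gu} for totally degenerate reduction, and Plessis and Sahoo \cite{PS} for more general bad reduction. However, the field displayed above is infinitely wildly ramified at every finite place. To our knowledge, the Question for this field has not been answered in the literature for any $A$.

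We answer the Question, for every $\Gamma$, whenever no geometrically simple factor of $A$ has potentially good reduction everywhere. In fact we prove more: a polynomial lower bound of Lehmer type, with $\Gm$ replaced by a semiabelian variety.

\begin{theorem}
\label{Main}
Let $S$ be a semiabelian variety over $K$ with abelian quotient $B$ $($possibly zero$)$. Let $\Gamma\subset S(\Qb)$ be a subgroup of finite rank and put $L=K^{\ab}(\Gamma)$. Assume that
\begin{itemize}
\item[$(*)$] for each simple factor $A'$ of $A_{\Qb}$, there is a finite place of $\Qb$ at which $B$ has potentially good reduction and $A'$ does not.
\end{itemize}
Then there is a constant $c>0$ such that the following hold for every $P\in A(\Qb)$, with $D=[L(P):L]$.

\noindent
{\rm (1)} If $P$ is not a torsion point, then $\hh(P)\ge cD^{-2g-16}$.

\noindent
{\rm (2)} If $P$ is a torsion point, then its order is at most $c^{-1}D^{3g}$.
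\end{theorem}

Here $\Gamma$ may contain all torsion points of $S$ and all division points of its own elements. For elliptic curves the theorem gives the following statement, in which no supersingular prime is required.

\begin{corollary}
Let $E$ be an elliptic curve over $K$ whose $j$-invariant is not integral at a finite place $v$. Let $L$ be either

\noindent
{\rm (a)} the field generated over $K(\mu_\infty)$ by the roots of all orders of finitely many elements of $K$, or

\noindent
{\rm (b)} the field $K(B_{\tors})$, where $B$ is an abelian variety over $K$ with potentially good reduction at $v$.

\noindent
Then, for every finite extension $L'$ of $L$, the group $E(L')$ has the Bogomolov property and its torsion subgroup is finite.
\end{corollary}

The proof works at a single place of bad reduction. As in \cite{AD,Ba}, we distinguish whether or not inertia moves the point $P$. If it does, then a difference $P'-P$ of two conjugates lies in the kernel of the tropicalization map at some place. We show, by counting conjugates of inertia elements as in \cite{Ha}, that one and the same difference does so at a definite proportion of the places. This forces its height to be large. No information on higher ramification groups is needed.

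\vspace{5mm}
\noindent
{\bf Notation :}
Algebraic extensions of $\Q$ are taken inside $\Qb$, and $G_F$ is the absolute Galois group of a field $F$. Profinite groups carry their Haar probability measures. For a finite place $v$ of $K$, we write $\cO_v$ for the valuation ring of $K_v$ and $\C_v$ for the completion of $\overline{K}_v$. We write $T_p$ and $V_p$ for the integral and rational $p$-adic Tate modules. The constants $c_i$, and those implied by $\ll$ and $\gg$, depend only on the fixed data. They never depend on the point under consideration or on its degree.

\section{Proof}

\subsection{Some auxiliary results}
\label{aux}

In this subsection, $A$ is geometrically simple and has split semistable reduction of toric rank $t\ge1$ at a place $v$ of $K$ above a prime $p$. We fix an embedding $\Qb\subset\overline{K}_v$ and let $I\subset G_K$ be the corresponding inertia group.

Any two symmetric ample line bundles give comparable N\'eron--Tate heights. So we may suppose that $\hh$ is attached to a symmetric very ample line bundle $\cL$, rigidified at the origin, which gives a projectively normal embedding. At each place $w$ we give $\cL$ its canonical metric $\|\cdot\|_w$ \cite[\S9.5]{BG}. For these metrics, the isomorphisms $[n]^*\cL\simeq\cL^{n^2}$ and the isomorphism of the theorem of the cube are isometries. If $F/K$ is finite, $x\in A(F)$ and $\lambda$ is a non-zero $F$-rational vector in the fiber $\cL_x$, then
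\begin{equation}
\label{height}
\hh(x)=-\sum_w\frac{[F_w:\Q_w]}{[F:\Q]}\log\|\lambda\|_w .
\end{equation}
The supremum norm of a section $s$ at $w$ is denoted by $\|s\|_{\sup,w}$.

We use the Raynaud uniformization (\cite{BL}; see also \cite[\S3]{FRSS}). There is an extension
\[
0\to\Gm^t\to\tilde A\overset{q}{\to}A_0\to0
\]
over $K_v$, where $A_0$ is an abelian variety with good reduction, and a lattice $Y\subset\tilde A(K_v)$ with $A^{\rm an}=\tilde A^{\rm an}/Y$. The valuation on $\Gm^t$, normalized to have values in $\Z^t$ on $K_v$-points, extends to a $G_{K_v}$-invariant homomorphism $\val\colon\tilde A(\C_v)\to\Q^t$. The subgroup $\val(Y)$ of $\Z^t$ has finite index, say $b$. We obtain a homomorphism
\[
\trop\colon A(\C_v)\to\Q^t/\val(Y).
\]
If $F/K_v$ is finite with ramification index $e$, then $A(F)=\tilde A(F)/Y$ and $\val(\tilde A(F))\subset e^{-1}\Z^t$. The ramification index of $K_v(x)/K_v$ is the size of the orbit $Ix$. Hence, for $x\in A(\Qb)$ and $\tau\in I$,
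\begin{equation}
\label{trop}
\trop(\tau x)=\trop(x),\qquad b\cdot\sharp(Ix)\cdot\trop(x)=0 .
\end{equation}

For $m\ge1$ we put $N=N(m)=\dim H^0(A,\cL^m)=\chi(\cL)m^g$.

\begin{lemma}
\label{local}
There are constants $c_1,m_1>0$ such that, for $m\ge m_1$, for any sections $s_1,\dots,s_N$ of $\cL^m$ over $\C_v$, and for any points $x_1,\dots,x_N$ in the kernel of $\trop$, we have
\[
\|\det(s_i(x_j))\|_v\le\exp(-c_1mN)\prod_{i=1}^N\|s_i\|_{\sup,v}.
\]
\end{lemma}

\begin{proof}
Raising the absolute value to a power only changes $c_1$, so we let a uniformizer of $K_v$ have absolute value $\exp(-1)$. By \cite[\S6]{BL}, the pull-back of $\cL$ to $\tilde A^{\rm an}$ is isomorphic, as a cubical line bundle, to $q^*\cH$ for an ample line bundle $\cH$ on $A_0$. Give $\cH$ the metric defined by its rigidified model over the abelian scheme, and write $\|\cdot\|_v=\exp(-\phi)\|\cdot\|_{\cH}$ on $\tilde A(\C_v)$. Both metrics are cubical, so $\phi(0)=0$ and the third differences of $\phi$ vanish. Moreover $\phi$ is bounded on each fiber of $\val$. It follows that $\phi$ is a polynomial of degree at most two in $\xi=\val(z)$. Choose $\beta\in\R^t$ and $\gamma>0$ with
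\[
\phi(\xi)\le\langle\beta,\xi\rangle+\gamma|\xi|^2 .
\]

The pull-back of a section $s$ of $\cL^m$ has a Fourier expansion $\sum_{k\in\Z^t}s^{(k)}$, where $s^{(k)}$ belongs to the space $W_k$ of sections $f$ of $q^*\cH^m$ with $f(yz)=y^kf(z)$ for $y\in\Gm^t$. The space $W_k$ is the space of sections of a twist of $\cH^m$ by an element of $\mathrm{Pic}^0(A_0)$. Thus $\dim W_k=\chi(\cH)m^{g-t}$.

Let $\val(z)=0$; at such a point the two metrics agree. Cauchy's inequality for the Laurent series $y\mapsto s(yz)$ on the set $\val(y)=\xi$ gives
\[
\|s^{(k)}(z)\|_v\le\|s\|_{\sup,v}\exp\bigl(\langle k+m\beta,\xi\rangle+m\gamma|\xi|^2\bigr)
\]
for $\xi\in\Q^t$, and by continuity for $\xi\in\R^t$. Taking $\xi=-(k+m\beta)/(2\gamma m)$, we get
\begin{equation}
\label{decay}
\|s^{(k)}(z)\|_v\le\|s\|_{\sup,v}\exp\left(-\frac{|k+m\beta|^2}{4\gamma m}\right).
\end{equation}
Let $W$ be the sum of the $W_k$ with $|k+m\beta|\le\delta m$. Its dimension is at most $(2\delta m+1)^t\chi(\cH)m^{g-t}$. Since $t\ge1$, we can fix $\delta>0$ and $m_1$ so that $\dim W\le N/2$ for $m\ge m_1$.

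Lift $x_j$ to a point $z_j$ with $\val(z_j)=0$. Write $s_i=s_i'+s_i''$, where $s_i'$ is the part of the Fourier expansion lying in $W$. By \eqref{decay},
\[
\|s_i'(z_j)\|_v\le\|s_i\|_{\sup,v},\qquad
\|s_i''(z_j)\|_v\le\|s_i\|_{\sup,v}\exp(-\delta^2m/(4\gamma)).
\]
Expand the determinant by linearity in each row. A term with more than $N/2$ rows of type $s_i'$ vanishes. The ultrametric inequality now gives the lemma with $c_1=\delta^2/(8\gamma)$.
\end{proof}

\begin{lemma}
\label{basis}
Fix a non-zero section $s_0\in H^0(A,\cL)$, and let $m=n^2$ be a square. Then $H^0(A_{\Qb},\cL^m)$ has a basis $s_1,\dots,s_N$ with $\|s_i\|_{\sup,w}=\|s_0\|_{\sup,w}$ for all $i$ and all places $w$ of $\Qb$.
\end{lemma}

\begin{proof}
The section $[n]^*s_0$ of $\cL^m$ has the required norms. The theta group of $\cL^m$ acts irreducibly on $H^0(A_{\Qb},\cL^m)$ \cite[\S1, Theorem 2]{Mu}, and each of its elements is a scalar times an element of finite order. So the images of $[n]^*s_0$ under the elements of finite order span this space. It remains to see that such elements are isometries. An element of the theta group multiplies the metric at $w$ by $\exp(\psi)$ for a bounded function $\psi$ on $A$. Since the metric is cubical, $\psi-\psi(0)$ is additive, and hence zero. If the element has finite order, then the constant $\psi$ is zero.
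\end{proof}

For $Q\in A(\Qb)$, we define $\theta(Q)$ to be the measure of the set
\[
\{\sigma\in G_K\mid\trop(\sigma Q)=0\}.
\]
The next proposition is a quantitative form of the equidistribution principle behind \cite{BP,Gu,PS}. We prove it by Laurent's method of interpolation determinants.

\begin{proposition}
\label{key}
For every $\varepsilon>0$ there is a constant $C>0$ as follows. If $X\ge1$ and $\theta(Q)\ge1/X$, then either $Q$ is a torsion point of order at most $CX^{g+\varepsilon}$, or
\[
\hh(Q)\ge C^{-1}X^{-2g-1-\varepsilon}.
\]
\end{proposition}

\begin{proof}
As $A$ is geometrically simple, Philippon's zero estimate \cite[Th\'eor\`eme 2.1]{Ph} takes the following form. There is an integer $c_2>0$ such that, if a finite set $\Sigma\subset A(\Qb)$ contains $0$ and a non-zero section of $\cL^m$ vanishes on all sums of $g$ elements of $\Sigma$, then $\sharp\Sigma\le c_2m^g$.

Let $m\ge m_1$ be a square, and suppose that the order of $Q$ is infinite or greater than $c_2m^g$. Take $\Sigma=\{kQ\mid0\le k\le c_2m^g\}$. Then no non-zero section of $\cL^m$ vanishes at all the points $kQ$ with $0\le k\le gc_2m^g$. Hence there are integers $k_1,\dots,k_N$ in this range such that
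\[
\Delta:=\det(s_i(k_jQ))\in\bigotimes_{j=1}^N\cL^m_{k_jQ}
\]
is not zero, where $s_1,\dots,s_N$ is the basis of Lemma \ref{basis}.

Let $F/K$ be a finite Galois extension over which $Q$ and the $s_i$ are defined. At a finite place $w$ of $F$ we have $\log\|\Delta\|_w\le N\log\|s_0\|_{\sup,w}$. At an infinite place the same holds after adding $N\log N$ on the right. The places above $v$ are induced by the embeddings $\sigma\colon F\to\overline{K}_v$ for $\sigma\in\Gal(F/K)$, and each $\sigma$ contributes the weight $[K_v:\Q_p]/[F:\Q]$ in \eqref{height}. If $\trop(\sigma Q)=0$, then Lemma \ref{local}, applied to the sections $\sigma s_i$ and the points $k_j\sigma Q$, improves our bound by $c_1mN$. Summing over all places and using \eqref{height}, we obtain
\[
m(gc_2m^g)^2\,\hh(Q)\ge\frac mN\sum_{j=1}^N\hh(k_jQ)\ge\frac{c_3m}{X}-c_4-\log N
\]
with constants $c_3,c_4>0$.

Now let $m\ge m_1$ be the smallest square with $c_3m\ge2X(c_4+\log N(m))$. Then $m\ll X\log(2X)$. Either $Q$ has order at most $c_2m^g$, or the inequality above gives $\hh(Q)\gg X^{-1}m^{-2g}$.
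\end{proof}

We also need an averaging lemma and a fact on finite $p$-groups.

\begin{lemma}
\label{average}
Let $f$ be a measurable function on a probability space with finitely many values, all of them positive integers. Let $m\ge1$ be an integer and $\eta>0$. Suppose that each prime power exactly dividing $m$ divides $f$ with probability at least $\eta$. Then $\max f\ge m^{\eta}$.
\end{lemma}

\begin{proof}
The mean of $\log f$ is at least $\sum_{\ell^k\|m}\eta\log\ell^k=\eta\log m$.
\end{proof}

\begin{proposition}[{\cite{HL,Fe,Ma}}]
\label{powerful}
In a finite powerful $p$-group $\Pi$, the equation $x^p=1$ has exactly $[\Pi:\Pi^p]$ solutions. In particular, it has at most $p^d$ solutions if $\Pi$ is generated by $d$ elements.
\end{proposition}

\subsection{Proof of the main theorem}

Enlarging $L$ can only decrease $[L(P):L]$, so we are free to enlarge $K$ and $L$. Thus we may suppose that there is a $K$-isogeny $(\varphi_i)\colon A\to\prod_iA_i$ with each $A_i$ geometrically simple. We have $\hh(P)\gg\sum_i\hh(\varphi_i(P))$. If all the $\varphi_i(P)$ are torsion points, then so is $P$, and its order is at most the degree of the isogeny times the product of their orders. Hence we can treat each $A_i$ separately, at the place given by $(*)$. After a further finite extension of $K$, we are in the following situation.

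\begin{itemize}
\item[(H)] $A$ and $v$ are as in Subsection \ref{aux}. The variety $S$ is an extension of $B$ by $\Gm^r$, and $B$ has good reduction at $v$. Every element of $\Gamma$ has a positive multiple in a fixed finitely generated subgroup $\Gamma_0$ of $S(K)$.
\end{itemize}

Let $U$ be the maximal algebraic extension of $K$ unramified at all places above $v$, and let $\pi\in K$ be a uniformizer at $v$. We define Galois extensions of $K$ by
\[
M_0=UK^{\ab}(S[p^\infty]),\qquad M=M_0(p^{-\infty}\Gamma_0),\qquad
L=M(\pi^{1/n}\mid p\nmid n),
\]
where $p^{-\infty}\Gamma_0$ is the set of points of $S$ with a $p$-power multiple in $\Gamma_0$.

This new field $L$ contains $K^{\ab}(\Gamma)$. To see this, it is enough to consider the $n$-division points of an element $x\in\Gamma_0$ for $p\nmid n$. Since $B$ has good reduction, $S$ extends to an extension $\mathcal S$ of an abelian scheme by $\Gm^r$ over $\cO_v$. We can write $x=x_1+x_2$, where $x_1\in S(K)\cap\mathcal S(\cO_v)$ and $x_2$ is a point of $\Gm^r$ whose coordinates are powers of $\pi$. Multiplication by $n$ is finite \'etale on $\mathcal S$, so the $n$-division points of $x_1$ are defined over $U$. Those of $x_2$ are defined over $U(\pi^{1/n})$. Theorem \ref{Main} is therefore a consequence of the next statement.

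\begin{proposition}
\label{Main'}
Assume {\rm (H)} and let $L$ be the field just defined. Let $P\in A(\Qb)$ and $D=[L(P):L]$. If $P$ is a torsion point, then its order is $\ll D^3$. Otherwise $\hh(P)\gg D^{-2g-16}$.
\end{proposition}

\begin{proof}
Since $L/K$ is Galois, all $G_K$-conjugates of a point have the same degree over $L$. We use this without further mention. The proof rests on two claims.

\begin{claim}
\label{claim1}
Let $Q\in A(\Qb)$ be a non-torsion point with $[L(Q):L]\le D$. Suppose that $\sigma Q-Q$ is zero or of infinite order for every $\sigma\in G_K$. Then $\hh(Q)\gg D^{-2g-3-1/9}$.
\end{claim}

\begin{claim}
\label{claim2}
Let $R\in A(\Qb)$ be a torsion point with $[L(R):L]\le D$. Then the prime-to-$p$ part of its order is $\ll D^{10/9}$, and the $p$-part is $\ll D$.
\end{claim}

We first deduce the proposition from them. Claim \ref{claim2} settles the torsion case, so let $P$ have infinite order. The elements $\sigma\in G_K$ for which $\sigma P-P$ is a torsion point form an open subgroup $G'$. For $\sigma\in G'$, let $f(\sigma)$ be the order of $\sigma P-P$, and let $m$ be the least common multiple of these finitely many integers. If $\ell^k$ exactly divides $m$, then the $\sigma\in G'$ with $\ell^k\nmid f(\sigma)$ form the stabilizer of $(m/\ell)P$. This is a proper subgroup of $G'$, so its measure in $G'$ is at most $1/2$.

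The points $\sigma P-P$ have degree at most $D^2$ over $L$. By Claim \ref{claim2}, the $p$-part of $m$ is $\ll D^2$. By Claim \ref{claim2} and Lemma \ref{average}, applied with $\eta=1/2$ to the prime-to-$p$ parts of $f$ and $m$, the prime-to-$p$ part of $m$ is $\ll D^{40/9}$. Thus $m\ll D^{58/9}$. The point $Q=mP$ satisfies the hypothesis of Claim \ref{claim1}, and therefore
\[
\hh(P)=m^{-2}\hh(Q)\gg D^{-116/9}D^{-2g-3-1/9}=D^{-2g-16}.
\]

Before proving the claims, we describe the ramification of $L/K$ at $v$. The group $G_U$ is the closed normal subgroup of $G_K$ generated by $I$. By class field theory, $\Gal(UK^{\ab}/U)$ is a quotient of $\cO_v^{\times}$. The Galois group of $K(p^{-\infty}\Gamma_0)/K$ is a closed subgroup of some $GL_n(\Z_p)$. Hence $\Gal(M/U)$ is a compact $p$-adic Lie group. Such a group is topologically finitely generated, so it has an open characteristic pro-$p$ subgroup. By \cite[Corollary 4.3]{DDMS} it has an open characteristic subgroup $\cP$ which is a powerful pro-$p$ group. Let $e_0$ be the index of $\cP$ and $d$ its number of generators. Let $H\subset G_U$ be the inverse image of $\cP$, and put $J=I\cap H$. Then $H$ is normal in $G_K$, and $J$ is normal in $I$ of index dividing $e_0$.

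The group $H/G_L$ is a closed subgroup of
\[
\cP\times\Gal\bigl(U(\pi^{1/n}\mid p\nmid n)/U\bigr)
\]
which surjects onto $\cP$. The second factor is procyclic of order prime to $p$. So $H/G_L$ is the direct product of $\cP$ and a procyclic group of order prime to $p$. By Proposition \ref{powerful}, a finite quotient of $H/G_L$ has at most $p^d$ subgroups of any given prime order. As $H$ is normal in $G_K$, we obtain the following.

\begin{itemize}
\item[$(\dagger)$] In any finite quotient of $\Gal(L/K)$, a subgroup of prime order of the image of $J$ has at most $p^d$ conjugates.
\end{itemize}

\medskip
\noindent
\emph{Proof of Claim \ref{claim1}.}
Let $\Omega$ be the set of $G_L$-orbits in $G_KQ$. Each of them has at most $D$ elements. The group $\Gal(L/K)$ acts transitively on $\Omega$. Let $\bar G$ be its image in the symmetric group of $\Omega$, and let $\bar J\subset\bar G$ be the image of $J$. We apply Proposition \ref{key} with $\varepsilon=1/9$.

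Suppose first that $\bar J$ is trivial. Then $J\sigma Q\subset G_L\sigma Q$ for every $\sigma\in G_K$, so $\sharp(I\sigma Q)\le e_0D$. The function $\sigma\mapsto\sharp(I\sigma Q)$ takes some value $e\le e_0D$ on a set of measure at least $1/(e_0D)$. By \eqref{trop} we have $\theta(beQ)\ge1/(e_0D)$, whence
\[
\hh(Q)=(be)^{-2}\hh(beQ)\gg D^{-2g-3-1/9}.
\]

Suppose next that $\bar J$ is not trivial, and choose a subgroup $Z\subset\bar J$ of prime order. Since $\bar G$ acts faithfully and transitively, some conjugate $Z_0$ of $Z$ contains an element $z$ which moves the orbit $\omega=G_LQ$. By $(\dagger)$, the set of $\sigma\in G_K$ with $\sigma^{-1}Z\sigma=Z_0$ has measure at least $p^{-d}$. For each such $\sigma$, choose $\tau\in J$ such that $\sigma^{-1}\tau\sigma$ maps to $z$, and put $Q_\sigma=\sigma^{-1}\tau\sigma Q$. Then $Q_\sigma\in z\omega$, and \eqref{trop} gives
\[
\trop(\sigma(Q_\sigma-Q))=\trop(\tau\sigma Q)-\trop(\sigma Q)=0 .
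\]
The set $z\omega$ has at most $D$ elements, so one of them, say $Q'$, satisfies $\theta(Q'-Q)\ge1/(p^dD)$. We have $Q'\ne Q$ because $z\omega\ne\omega$. By hypothesis, $Q'-Q$ then has infinite order, and
\[
4\hh(Q)\ge\hh(Q'-Q)\gg D^{-2g-1-1/9}.
\]
This proves Claim \ref{claim1}.

\medskip
\noindent
\emph{Proof of Claim \ref{claim2}.}
The primary components of $R$ are multiples of $R$. So we may assume that the order of $R$ is either prime to $p$ or a power of $p$.

Suppose that it is prime to $p$. We use the relation $z\tau z^{-1}=\tau^{\chi(z)}$ in the Galois group of a Kummer extension, where $\chi$ is the cyclotomic character. Ozeki \cite{Oz} uses this relation to bound torsion over the local Kummer extensions considered by Kubo and Taguchi \cite{KT}. Here we combine it with a homothety.

By a theorem of Serre \cite[Th\'eor\`eme 3]{Wi}, there is an integer $c_5\ge1$ such that multiplication by any $c_5$-th power in $\widehat{\Z}^{\times}$ is induced on $A_{\tors}$ by an element of $G_K$. Let $A'_{\tors}$ be the prime-to-$p$ torsion subgroup of $A(\Qb)$, and choose $z\in G_K$ acting on it as $p^{c_5}$. By the Weil pairing, $z$ raises roots of unity of order prime to $p$ to the power $a=p^{2c_5}$.

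Since $A$ is semistable at $v$, the group $I$ acts on $A'_{\tors}$ through its tame quotient. Choose $\tau\in I$ which generates that quotient topologically and whose (supernatural) order is prime to $p$. Then $\tau_1=\tau^{e_0}$ lies in $J$ and has trivial image in the pro-$p$ group $\cP$, so $\tau_1\in G_M$. The element $z\tau_1z^{-1}\tau_1^{-a}$ fixes $M$, and by the Kummer relation it fixes $\pi^{1/n}$ for all $n$ prime to $p$. Thus it lies in $G_L$. On $A'_{\tors}$ it acts as $\tau^{-\nu}$, where $\nu=e_0(a-1)$, because $z$ acts as a scalar. It follows that $\sharp(I\sigma R)\le\nu D$ for every $\sigma\in G_K$. By \eqref{trop}, the order $o(\sigma)$ of $\trop(\sigma R)$ satisfies
\begin{equation}
\label{order}
o(\sigma)\le b\nu D .
\end{equation}

By Proposition \ref{key} with $X=10$, there is an integer $n_0\ge1$ which kills every torsion point $x$ with $\theta(x)\ge1/10$. Let $n$ be the order of $n_0R$, and let $\ell^k$ exactly divide $n$. If $R_\ell$ is the $\ell$-primary component of $R$, then $n_0$ does not kill $\ell^{k-1}R_\ell$. Hence $\theta(\ell^{k-1}R_\ell)<1/10$, and $\ell^k$ divides $o(\sigma)$ with probability at least $9/10$. Lemma \ref{average} and \eqref{order} give $n^{9/10}\le b\nu D$. So the order of $R$ is at most $n_0n\ll D^{10/9}$.

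For points of $p$-power order we need a lemma.

\begin{lemma}
\label{invariants}
Let $V=V_p(A)$, and let $\mathfrak h\subset\End(V)$ be the Lie algebra of the image of $G_L$. Then no non-zero vector of $V$ is killed by $\mathfrak h$.
\end{lemma}

\begin{proof}
The subspace $W$ killed by $\mathfrak h$ is $G_K$-stable. Let $\rho$ be the representation of $G_K$ on $W$. Then $\rho(G_L)$ is finite. The quotient $\rho(G_M)/\rho(G_L)$ is a compact $p$-adic Lie group of order prime to $p$, so $\rho(G_M)$ is finite too.

We show that $\rho(G_{M_0})$ is finite. By Kummer theory, $\Gal(M/M_0)$ embeds $G_K$-equivariantly into $\Hom(\Gamma_0,T_p(S))$. Hence $\mathfrak a=\Lie\rho(G_{M_0})$ is an abelian ideal of $\Lie\rho(G_K)$, and as a $G_K$-module it is a subquotient of a power of $V_p(S)$. By Faltings \cite{Fa}, $W$ is semisimple. So $\Lie\rho(G_K)$ is reductive, $\mathfrak a$ is central, and an open subgroup of $G_K$ acts trivially on $\mathfrak a$. On the other hand, the Frobenius eigenvalues on $V_p(S)$ at a place of good reduction not above $p$ are Weil numbers of non-zero weight. They are not roots of unity, so $\mathfrak a=0$.

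Next we show that $W$ is crystalline as a representation of $I$, which we view as the absolute Galois group of the completion of $K_v^{\rm ur}$. Let $V_0$ be the direct sum of $V_p(S)$ and the rational Tate module of a Lubin--Tate group over $\cO_v$. It comes from a $p$-divisible group over $\cO_v$, so it is crystalline. An element of $I$ acting trivially on $V_0$ fixes $U$, $K^{\ab}$ and $S[p^\infty]$, and so lies in $G_{M_0}$. Therefore the images of $I$ in $GL(W\oplus V_0)$ and in $GL(V_0)$ have the same dimension. Let $\mathbf G$ and $\mathbf G_0$ be their Zariski closures. By Sen's theorem \cite{Se}, the image of inertia in a Hodge--Tate representation is open in the group of $\Q_p$-points of its Zariski closure. Thus $\Lie\mathbf G\to\Lie\mathbf G_0$ is an isomorphism.

The representation $W\oplus V_0$ is semistable. On the Tannakian category which it generates, $D_{\rm st}$ is a fiber functor and the monodromy operator $\mathcal N$ is a tensor derivation of this functor. After an extension of scalars, $\mathcal N$ is therefore an element of $\Lie\mathbf G$. Its image in $\Lie\mathbf G_0$ is zero since $V_0$ is crystalline. Hence $\mathcal N$ vanishes on $D_{\rm st}(W)$.

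Finally, the uniformization gives an $\End_K(A)$-equivariant exact sequence
\[
0\to V_p(\tilde A)\to V\to Y\otimes\Q_p\to0 .
\]
The monodromy operator on $D_{\rm st}(V)$ is given by the non-degenerate pairing defined by $\val$ on $Y$ \cite{CI}, so its kernel is $D_{\rm st}(V_p(\tilde A))$. Consequently $W$ maps to zero in $Y\otimes\Q_p$. By \cite{Fa}, $W=uV$ for an idempotent $u\in\End_K(A)\otimes\Q_p$, and this $u$ kills $Y\otimes\Q_p$. But $Y\otimes\Q$ is a non-zero vector space over the division algebra $\End_K(A)\otimes\Q$. So $Y\otimes\Q_p$ is a non-zero free module over $\End_K(A)\otimes\Q_p$. We conclude that $u=0$ and $W=0$.
\end{proof}

We return to Claim \ref{claim2}, and let $R$ have order $p^k>1$. Put $T=T_p(A)$. Choose a basis $X_1,\dots,X_s$ of $\mathfrak h$ such that $X_i\in p^2\End(T)$ and $\exp(\Z_pX_i)$ lies in the image of $G_L$. By Lemma \ref{invariants} and the compactness of $T\smallsetminus pT$, there is an integer $c_6$ such that every $x\in T\smallsetminus pT$ satisfies $X_ix\notin p^{c_6}T$ for some $i$. Take $x$ lifting $R\in T/p^kT$, and take such an $i$. For $\lambda\in\Z_p$, the vector $\exp(\lambda X_i)x-x$ is the image of $\lambda X_ix$ under an automorphism of $T$. Hence $\exp(\lambda X_i)$ can fix $R$ only if $\lambda\in p^{k-c_6}\Z_p$. This gives $p^{k-c_6}\le\sharp(G_LR)\le D$. Claim \ref{claim2} follows, and with it Proposition \ref{Main'}.
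\end{proof}

We close with some comments on the scope of the result.

\begin{remark}
(1) The Question remains open when $A$ has a geometrically simple factor with potentially good reduction everywhere, for instance when $A$ has complex multiplication. Condition $(*)$ also excludes $B=A$, and our argument says nothing about the Weil height on $K(\Gamma)$. Thus we do not prove the conjectures of R\'emond and Plessis in full.

\noindent
(2) The field of Proposition \ref{Main'} is much larger than $K^{\ab}(\Gamma)$. It contains every extension of $K$ unramified at $v$, and the roots of order prime to $p$ of \emph{all} elements of $K$. In particular it contains $K(\sqrt[\ell^{\infty}]{K})$ for every prime $\ell\ne p$. Above $v$, its residue field is algebraically closed and its value group is $\Q$.

\noindent
(3) For that field, bad reduction at $v$ cannot be dispensed with. If $A$ has good reduction at $v$ and $P\in A(K)$ has infinite order, then the $n$-division points of $P$ with $p\nmid n$ lie in $A(U)$ and have height $\hh(P)/n^2$.

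\noindent
(4) We have not tried to optimize the exponent $2g+16$ or to make the constant $c$ explicit. The division points of a fixed non-torsion point show that the exponent cannot be smaller than $1/g$.
\end{remark}

\end{document}
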